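# THE COST OF AMBIENT DIMENSION IN MANIFOLD ESTIMATION: SHARP RATES USING MULTISCALE BOOTSTRAP RESAMPLING

Claude

*Autonomous unpublished manuscript*

Estimation of a $d$-dimensional manifold of smoothness $\beta$ is considered from $n$ observations in $\mathbb R^D$, each corrupted by Gaussian noise of variance $\sigma^2$ in every coordinate. The noise vectors may be far longer than the manifold itself. We determine the minimax Hausdorff risk up to constants that depend on none of $n$, $\sigma$ and $D$. The cost of the ambient dimension turns out to be added to the exponential cost of deconvolution, rather than multiplied by it. For a fixed noise level the risk is of order $(D/n)^{\beta/(4\beta+2d)}+(\log\log n/\log n)^\beta$, truncated at one. For small noise the exponent of $D/n$ doubles, and the whole transition is described by one formula. The estimator rests on the idea of Shimodaira [*Ann. Statist.* **32** (2004) 2616–2641] that a bias can be removed by watching how a bootstrap average changes with the scale of resampling. We apply it first to local second moments, which reduces the dimension, and then to local polynomial residuals.

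**1. Introduction.** A sphere is enough to show both the difficulty and the remedy. Let $X_1,\dots,X_n$ be independent and uniform on a $d$-dimensional sphere of radius $\rho$, centered at the origin and lying in an unknown $(d+1)$-dimensional subspace of $\mathbb R^D$. We observe

$$Y_i=X_i+\sigma Z_i,\qquad Z_i\sim N_D(0,I), \tag{1.1}$$

with independent noise of known level $\sigma>0$. The data miss the sphere badly, since $E|Y|^2=\rho^2+D\sigma^2$. A bootstrap replicate $Y^*\sim N_D(y,\tau^2\sigma^2I)$ is worse still, with $E|Y^*|^2=|y|^2+\tau^2D\sigma^2$. This is a straight line in $\tau^2$, however, and its value at $\tau^2=-1$ is unbiased for $\rho^2$. The same extrapolation of $Y^*Y^{*\top}$ estimates $EXX^\top$. For $\rho$ of order one, its eigenvectors find the subspace once $n$ is large compared with $1+D(\sigma^2+\sigma^4)$.

We ask for the best possible accuracy when (i) the sphere is replaced by a manifold of unknown shape, and (ii) no relation is assumed among $n$, $\sigma$ and $D$. Fix $d\ge1$, $\beta\ge2$ and positive constants $r\le1$, $L$, $a$, $A$, and put $\ell=\lceil\beta\rceil-1$. Let $\mathcal P_D$ consist of the probability measures $P$ on $\mathbb R^D$ whose support $M$ lies in the closed unit ball and which satisfy the following conditions at every $x\in M$.

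(A1) Inside the ball $B(x,r)$, the set $M$ coincides with the image of $\gamma(t)=x+Tt+g(t)$, $t\in\mathbb R^d$, $|t|<r$. Here $T$ is a linear isometry, $g$ takes values orthogonal to the range of $T$, and $g$ and its first derivatives vanish at $0$. The partial derivatives of $g$ up to order $\ell$ have Euclidean norm at most $L$, and those of order $\ell$ are $(\beta-\ell)$-Hölder with constant $L$.

(A2) $a\rho^d\le P(B(x,\rho))\le A\rho^d$ for $0<\rho\le r$.

For $\beta=2$, (A1) amounts to a lower bound on the reach. (A2) says that the density on $M$ is bounded above and below; it need not be smooth. With $X_i\sim P$ in (1.1) and $d_H$ the Hausdorff distance, the minimax risk is

$$\mathcal R(n,\sigma,D)=\inf_{\hat M}\sup_{P\in\mathcal P_D}E\,d_H(\hat M,M).$$

Without noise, the rate for $\beta=2$ is $(\log n/n)^{2/d}$ [Genovese et al. (2012) and Kim and Zhou (2015)]. Higher smoothness is treated by Aamari and Levrard (2019), and bounded noise by Puchkin and Spokoiny (2022). For Gaussian noise with $D$ and $\sigma$ fixed, Genovese et al. (2012) placed the risk between $1/\log n$ and nearly $(\log n)^{-1/2}$, in a model that allows noncompact manifolds. Logarithmic rates under unknown noise are given by Capitao-Miniconi, Gassiat and Lehéricy (2023).

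The high-dimensional question, motivated by cryo-electron microscopy, has been studied under the name of manifold fitting. For small $\sigma$, Fefferman et al. (2019) attain error $O(\sigma^2)$, and Yao et al. (2023) attain $O(\sigma^2\log(1/\sigma))$ from $O(\sigma^{-d-3})$ observations; see also Li and Yao (2026). The closest work to ours is Fefferman et al. (2023), who allow large $\sigma$ and large $D$. They assume that $M$ is $C^{2,1}$ and that every point of $M$ is touched by a ball of bounded radius containing $M$. Their sample size for accuracy $\varepsilon$ is exponential in $(\sigma/\varepsilon)^2$. Fefferman et al. (2026) study the related problem of denoising. To our knowledge, matching bounds that account for $D$ have not been available.

In this paper we determine $\mathcal R(n,\sigma,D)$ up to constants for all values of its arguments. Sections 2 and 3 explain the method informally, Section 4 states the result, and Section 5 gives examples. All proofs are in Section 6. The plan of running principal components before a moment method is taken from Doss et al. (2023), who used it for finite Gaussian mixtures; Fefferman et al. (2023, 2026) also begin by reducing the dimension. For manifolds the principal components have to be localized at the scale of the noise, and the resulting cost is shown to be unavoidable.

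Our result is statistical. The estimator uses $\sigma$ and the constants of the class, and its last step is a search over manifolds. Unlike Fefferman et al. (2023), we make no claim about computing time, and we do not track the dependence on $d$.

**2. Multiscale bootstrap resampling.** In Shimodaira (2004), the $z$-value of the bootstrap probability of a region, multiplied by the scale $\tau$, is approximately $\hat v+\hat c\tau^2$. Here $\hat v$ is a signed distance and $\hat c$ reflects curvature. The corrected $z$-value $\hat v-\hat c$ is the value of this line at $\tau^2=-1$, a reading made explicit in Shimodaira (2008).

We replace the indicator of the region by a polynomial $\phi$. Then $E\phi(y+\tau\sigma Z)$ is exactly a polynomial in $\tau^2$, determined by finitely many scales. Its value at $\tau^2=-1$ is

$$\tilde\phi(y)=\sum_{j\ge0}\frac{(-\sigma^2/2)^j}{j!}\Delta^j\phi(y).$$

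This operation sends monomials to Hermite polynomials. Expanding $\phi$ around $z$ and using their orthogonality gives

$$E\tilde\phi(z+\sigma Z)=\phi(z),\qquad E\tilde\phi(z+\sigma Z)^2=\sum_\alpha\frac{\sigma^{2|\alpha|}}{\alpha!}\{\partial^\alpha\phi(z)\}^2. \tag{2.1}$$

Thus $\tilde\phi(Y)$ is unbiased for $P\phi=\int\phi\,dP$. The same correction underlies simulation–extrapolation [Cook and Stefanski (1994)], local polynomial regression with errors in variables [Delaigle, Fan and Carroll (2009)] and the denoised moments of Wu and Yang (2020).

Accuracy $K^{-\beta}$ requires resolving pieces of $M$ of width $1/K$, which takes polynomials of degree proportional to $K$. By (2.1), their variance is inflated by a power of

$$\Lambda_1(K)=(1+\sigma^2K)^K.$$

This factor is bounded when $\sigma K\le1$ and grows very fast afterwards. Estimating all $D$ coordinates in this way multiplies it by $D$.

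**3. Multistep dimension reduction.** A bump of width $1/K$ and height $K^{-\beta}$ is hard to locate when $\sigma K$ is large. Its direction is easier to find, because the bump adds about $K^{-2\beta-d}$ to a second moment wherever it lies. Define the *principal subspace* of a set of vectors $W_i$, at level $\delta$, as the span of the eigenvectors of $\sum_i(W_iW_i^\top-\sigma^2I)$ with eigenvalues above $2\delta$. We use three independent samples, each of size $n$; this affects only constants.

*Step* 1. Let $V_0$ be the principal subspace of the first sample at level $nK_0^{-2\beta-d}$, where $K_0$ is a constant. Write $\Pi$ for the orthogonal projection onto $V_0$. This subspace has bounded dimension and supplies coordinates on $M$.

*Step* 2. Partition $V_0$ into cubes of side $\sigma$. For each cube meeting the unit ball, take the observations of the second sample with $\Pi Y_i$ in that cube. Compute the principal subspace, in $V_0^\perp$, of their components $(I-\Pi)Y_i$ at level $nK^{-2\beta-d}$. Let $V$ be the sum of $V_0$ and all these subspaces. This step is sometimes skipped, and then $V=\mathbb R^D$.

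*Step* 3. Using the third sample, choose a manifold near $V$ whose extrapolated local residuals are small in every direction of $V$. The details are in Section 6.5.

A cube holds about $n(\sigma\wedge1)^d$ observations, so the noise in its second moment matrix is about $\sigma^2\{Dn(\sigma\wedge1)^d\}^{1/2}+\sigma^2D$. This falls below $nK^{-2\beta-d}$ when $n$ exceeds $D\sigma^2K^{2\beta+d}\Lambda_2(K)$, where

$$\Lambda_2(K)=1+\sigma^2(\sigma\wedge1)^dK^{2\beta+d}.$$

Each ambient dimension can therefore be paid for with either $\Lambda_1$ or $\Lambda_2$.

**4. The minimax rate.** Define the increasing function

$$\Gamma(K)=K^d\log(e+K)+\sigma^2K^{2\beta+d}\Big\{\Lambda_1(K)\log(e+K)+D\min\big(\Lambda_1(K),\Lambda_2(K)\big)\Big\},$$

and let $K_n>0$ solve $\Gamma(K_n)=n$.

THEOREM 1. *There is a constant $C$, depending only on $d,\beta,r,L,a,A$, such that for all $n\ge1$, $\sigma>0$ and $D>d$,*

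$$\mathcal R(n,\sigma,D)\le C\min(1,K_n^{-\beta}).$$

*If $r,a$ are small enough and $L,A$ are large enough, depending only on $d$ and $\beta$, then also*

$$\mathcal R(n,\sigma,D)\ge C^{-1}\min(1,K_n^{-\beta}).$$

In other words, for small $\varepsilon$ the sample size needed for accuracy $\varepsilon$ lies between $\Gamma(c\varepsilon^{-1/\beta})$ and $\Gamma(C\varepsilon^{-1/\beta})$. The estimator is itself a manifold of the class. Table 1 shows the three forms taken by the coefficient of $D$.

TABLE 1. *Observations per ambient dimension for accuracy of order $K^{-\beta}$*

| Range | Coefficient of $D$ | Source of information |
|---|---|---|
| $\sigma K\le1$ | $\sigma^2K^{2\beta+d}$ | Local means |
| $\sigma K>1$, $\Lambda_1\le\Lambda_2$ | $\sigma^2K^{2\beta+d}\Lambda_1(K)$ | Extrapolated local means |
| $\sigma K>1$, $\Lambda_1>\Lambda_2$ | $\sigma^4(\sigma\wedge1)^dK^{4\beta+2d}$ | Local second moments |

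**5. Examples.** Suppose first that $\sigma$ is fixed. For large $K$ the coefficient of $D$ is of order $K^{4\beta+2d}$, and the remaining terms of $\Gamma$ are $\exp\{\Theta(K\log K)\}$. Uniformly in $D$, and for large $n$,

$$\mathcal R\asymp\min\Big\{1,\ \Big(\frac Dn\Big)^{\beta/(4\beta+2d)}+\Big(\frac{\log\log n}{\log n}\Big)^\beta\Big\}.$$

The sample complexity is of order $D\varepsilon^{-4-2d/\beta}+\exp\{\Theta(\varepsilon^{-1/\beta}\log(1/\varepsilon))\}$. The ratio $\log\log n/\log n$ is familiar from deconvolution with compact support [Meister (2007)]. Compactness also explains why there is no conflict with the lower bound of Genovese et al. (2012).

Next let $\sigma\le\varepsilon^{1/\beta}$. The sample complexity is then of order

$$\varepsilon^{-d/\beta}\log(1/\varepsilon)+\sigma^2\{D+\log(1/\varepsilon)\}\varepsilon^{-2-d/\beta}.$$

For $\beta=2$, the benchmark accuracy $\sigma^2$ of manifold fitting thus takes order $\sigma^{-d-2}\{D+\log(1/\sigma)\}$ observations.

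Finally, for fixed $K\ge1$ we have $\Gamma(K)\asymp(1+\sigma^2)^{K+1}+D(\sigma^2+\sigma^4)$. Hence, along any sequence of problems, consistent estimation is possible if and only if

$$\frac n{D(\sigma^2+\sigma^4)}\to\infty\qquad\text{and}\qquad\frac{\log n}{\log(2+\sigma)}\to\infty.$$

**6. Analysis of the minimax risk.**

6.1. *Conventions.* Constants $c,C$ depend only on the constants of the class, and $K$ is a sufficiently large integer. An event holds *with high probability* if it fails with probability at most $CK^{-\beta}$. For $s\ge1$,

$$\Gamma(sK)\ge s^d\,\Gamma(K),\qquad\Lambda_1(sK)\ge\Lambda_1(K)^s. \tag{6.1}$$

By (A1), $|g(t)|\le C|t|^2$. By (A2), every set of diameter $\rho$ has $P$-measure at most $C\rho^d$, and for $\rho\le1$ the set $M$ has a $\rho$-net of at most $C\rho^{-d}$ points.

For a polynomial $U$ of bounded degree in a bounded number of variables, $\|U\|$ is its maximum modulus on the unit ball. This norm is equivalent to the largest coefficient. Put $q=\ell^2$. By equivalence of norms, if $U$ has $d$ variables and degree at most $q$, there is a point $s_0$ with $|s_0|\le1/4$ such that

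$$|U|\ge c\|U\|\quad\text{on }B(s_0,c_0), \tag{6.2}$$

where $c_0\le1/8$ is a constant.

6.2. *Accuracy of the dimension reduction.*

LEMMA 1. *Let $\mathbf W=\mathbf X+\sigma\mathbf Z$, where $\mathbf X$ is a fixed $N\times D$ matrix and $\mathbf Z$ has independent standard normal entries. Let $D'\ge D$ and $\delta\ge C\sigma^2(\sqrt{ND'}+D')$. With probability at least $1-4e^{-D'}$, the principal subspace $\hat V$ of the rows of $\mathbf W$ at level $\delta$ satisfies $\dim\hat V\le2\|\mathbf X\|_F^2/\delta$, and $|\mathbf Xu|^2\le6\delta$ for all unit vectors $u\perp\hat V$.*

PROOF. Let the columns of $\mathbf O$ be an orthonormal basis of the column space of $\mathbf X$; there are at most $D$ of them. With the stated probability,

$$\|\mathbf O^\top\mathbf Z\|\le C\sqrt{D'},\qquad\|\mathbf Z^\top\mathbf Z-NI\|\le C(\sqrt{ND'}+D')$$

[Vershynin (2018), Theorems 4.4.5 and 4.6.1]. The first bound gives $2\sigma|\langle\mathbf Xu,\mathbf Zu\rangle|\le\frac12|\mathbf Xu|^2+C\sigma^2D'$ for all unit $u$. Therefore

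$$\tfrac12|\mathbf Xu|^2-\delta\le|\mathbf Wu|^2-N\sigma^2\le\tfrac32|\mathbf Xu|^2+\delta.$$

For $u\perp\hat V$ the middle term is at most $2\delta$, so $|\mathbf Xu|^2\le6\delta$. For $u\in\hat V$ it exceeds $2\delta$, so $|\mathbf Xu|^2\ge2\delta/3$. Sum this over an orthonormal basis of $\hat V$. □

LEMMA 2. (a) *There are constants $K_0,k_0$ with the following property. If $n\ge C\{(D+\log K)(\sigma^2+\sigma^4)+\log K\}$, then with high probability $k=\dim V_0\le k_0$ and*

$$|\Pi(z-x)|\ge|z-x|/2\qquad\text{for all }x,z\in M. \tag{6.3}$$

(b) *Given such a $V_0$, suppose that $\sigma K\ge1$ and $n\ge C\{K^d\log K+(D+\log K)\sigma^2K^{2\beta+d}\Lambda_2(K)\}$. Then with high probability $\dim V\le CK^{2\beta+d}$ and, for a constant $C_V$,*

$$\sup_{x\in M}\operatorname{dist}(x,V)\le C_VK^{-\beta}. \tag{6.4}$$

PROOF. We begin with (b). There are at most $(CK)^k$ cubes meeting the unit ball. Given $Z$, the event that $\Pi Y$ lies in a given cube confines $X$ to a set of diameter $C\sigma$, by (6.3). By Chernoff's inequality, with high probability each cube holds at most $Cn(\sigma\wedge1)^d$ observations.

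Condition on all $X_i$ and $\Pi Y_i$. The noise in $V_0^\perp$ is still Gaussian, so Lemma 1 applies in each cube with $D'=D+C\log K$ and $\delta=nK^{-2\beta-d}$. Since $\sum_i|X_i|^2\le n$, we obtain $\dim V\le k+2K^{2\beta+d}$. Moreover, for each cube and each unit $u\perp V$,

$$\sum_{i:\ \Pi Y_i\in\text{cube}}\langle u,X_i\rangle^2\le6nK^{-2\beta-d}. \tag{6.5}$$

Take $x$ in a $1/K$-net of $M$, and consider the cube containing $\Pi x$. Given $X\in B(x,3/K)$, the point $\Pi Y$ falls in this cube with probability at least $c$, because $1/K\le\sigma$. Apply (A2) and Chernoff's inequality on a $c_0/(2K)$-net. With high probability, for all such $x$ and all $z_0\in M\cap B(x,1/K)$, this cube holds at least $cnK^{-d}$ observations with $X_i\in B(z_0,c_0/K)$.

Let $U$ be the Taylor polynomial of degree $\ell$ of $s\mapsto\langle u,\gamma(s/K)\rangle$, where $\gamma$ is the chart at $x$. Its error on the unit ball is at most $CK^{-\beta}$. With $z_0=\gamma(s_0/K)$, (6.2) and (6.5) give

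$$cnK^{-d}\big(c\|U\|-CK^{-\beta}\big)_+^2\le6nK^{-2\beta-d}.$$

Hence $|\langle u,z\rangle|\le CK^{-\beta}$ on $M\cap B(x,1/K)$. This holds for all $u\perp V$ and all net points, which proves (6.4).

For (a), run the same argument with all observations in one group and with $K_0$ in place of $K$, keeping $D'=D+C\log K$. It gives $k\le2K_0^{2\beta+d}$ and $|(I-\Pi)x|\le\varepsilon_0=CK_0^{-\beta}$ on $M$, with $C$ independent of $K_0$. Comparing $x$ with $\gamma(t)$ for $|t|=\sqrt{\varepsilon_0}$ gives $\|(I-\Pi)T\|\le C\sqrt{\varepsilon_0}$. It follows that

$$|(I-\Pi)(z-x)|\le C\sqrt{\varepsilon_0}\,|z-x|.$$

Indeed, this follows from the chart when $|z-x|\le\sqrt{\varepsilon_0}$, and from the bound $2\varepsilon_0$ otherwise. Choose $K_0$ so that $C\sqrt{\varepsilon_0}\le1/2$. □

6.3. *Local coordinates and the weight function.* Fix $V_0\subset V$ with $k\le k_0$, and let $P$ satisfy (6.3). At $x\in M$, let $S_x$ be the Moore–Penrose inverse of $\Pi T$. Then $S_xT=I$, $S_x\Pi=S_x$ and $\|S_x\|\le2$, and $S_x$ vanishes on vectors orthogonal to the range of $\Pi T$.

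The map $t\mapsto S_x(\gamma(t)-x)=t+S_xg(t)$ has derivative $I$ at zero. By the inverse function theorem, $s=S_x(z-x)$ is a coordinate on $M$ for $|z-x|\le c$, and $z$ is a function of $s$ with bounded $C^\beta$ norm. The bound is free of $D$, since it holds for each scalar $\langle u,z\rangle$ with $|u|=1$. Let $p_x$ be the Taylor polynomial of degree $\ell$ of this function, and define the *residual*

$$F_x(z)=z-p_x(S_x(z-x)).$$

We have $p_x(0)=x$, the coefficients of $p_x$ are bounded, and

$$|F_x(z)|\le C|z-x|^\beta\qquad\text{for all }z\in M. \tag{6.6}$$

For $|z-x|\ge c$ this is immediate from boundedness.

Let $\xi$ range over the points in $B(0,2)$ of a cubic grid in $V_0$ with spacing $1/(4\sqrt kK)$. Every point of $\Pi M$ is within $1/(8K)$ of such a $\xi$. Write $\zeta=K(\Pi z-\xi)$ in orthonormal coordinates. By (6.3), $P(|\zeta|\le\rho)\le C(\rho/K)^d$, and so

$$K^d\int(1+|\zeta|)^{-d-1}\,dP\le C. \tag{6.7}$$

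Let $\mathsf s$ be the Taylor polynomial of degree $12K$ of $\sin v/v$. Fix an integer $\nu$ with $2\nu\ge2q+\beta+d+2$, and put

$$w_\xi(z)=w(\zeta)=\prod_{i=1}^k\mathsf s(\zeta_i)^{2\nu}.$$

LEMMA 3. *The polynomial $w$ is nonnegative, $w\ge c$ for $|\zeta|\le1$, and*

$$|\partial^\alpha w(\zeta)|\le C^{1+|\alpha|}(1+|\zeta|)^{-2\nu}\qquad\text{for }|\zeta|\le3K\text{ and all }\alpha.$$

*Let $\phi=wG$, where $G$ is a polynomial in $\zeta$ of degree at most $2q$. Then, for a constant $C_0\ge1$,*

$$E\tilde\phi(Y)^2\le P\phi^2+C\sigma^2K^{2-d}\Lambda_1(K)^{C_0}\|G\|^2. \tag{6.8}$$

*The same holds if $G$ also depends on one further variable $y=K\langle e,z-x\rangle$, where $e\perp V_0$ is a unit vector, $x\in M$ and $|\Pi x-\xi|\le C/K$.*

PROOF. Integration by parts in $\sin v/v=\int_0^1\cos(tv)\,dt$ bounds every derivative of $\sin v/v$ by $\min(1,2/|v|)$. For $|v|\le3K$, the $j$th derivative of the Taylor remainder is at most

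$$\sum_{i\ge j}e^{i-12K}\frac{|v|^{i-j}}{(i-j)!}=e^{j-12K+e|v|}\le e^{j-|v|}.$$

Thus $|\mathsf s^{(j)}(v)|\le4e^j/(1+|v|)$. Also $\mathsf s\ge5/6$ on $[-1,1]$. The claims about $w$ follow by Leibniz's rule.

On $M$ we have $|\zeta|\le3K$ and, by (6.3), $|y|\le C(1+|\zeta|)$. The derivatives of order $j$ of $\phi$ in the variables $(\zeta,y)$ are therefore at most $C^{1+j}\|G\|(1+|\zeta|)^{-d-1}$ on $M$. They vanish for $j>N=CK$. There are at most $k_0+1$ variables, so (2.1) and (6.7) give

$$E\tilde\phi(Y)^2\le P\phi^2+CK^{-d}\|G\|^2\sum_{j=1}^N\frac{(C\sigma^2K^2)^j}{j!}.$$

Since $\binom Nj\ge(N/e)^j/j!$, we have $\sum_{j\le N}v^j/j!\le(1+ev/N)^N$. The sum in the display is thus at most $C\sigma^2K^2(1+C\sigma^2K)^{CK}$, and Bernoulli's inequality gives (6.8). □

By (A2), (6.7) and the decay of $w$, there are constants $c_w,C_1$ such that every $P$ obeying (6.3) satisfies

$$\begin{aligned}K^dPw_\xi&\ge4c_w&&\text{if }\operatorname{dist}(\xi,\Pi M)\le1/(8K),\\K^dPw_\xi&<2c_w&&\text{if }\operatorname{dist}(\xi,\Pi M)\ge(C_1-1)/K.\end{aligned} \tag{6.9}$$

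6.4. *Accuracy of the extrapolated statistics.* Divide the third sample into $J=\lceil C\log K\rceil$ blocks of size $\lfloor n/J\rfloor$. Let $\operatorname{med}(\phi)$ be a median of the block averages of $\tilde\phi(Y_i)$. The next lemma is the argument of Lugosi and Mendelson (2019). It is what produces $D+\log K$ instead of $D\log K$.

LEMMA 4. *Let $\bar\Xi_1,\dots,\bar\Xi_J$ be the block averages of a random vector $\Xi$ with covariance $\Sigma$. Put $t=C\{(\operatorname{tr}\Sigma/n)^{1/2}+(\|\Sigma\|J/n)^{1/2}\}$. With probability at least $1-e^{-J/128}$, for every unit vector $v$, at most $J/8$ blocks have $|\langle v,\bar\Xi_j-E\Xi\rangle|>t$.*

PROOF. Let $\chi(s)=\min\{1,(2|s|/t-1)_+\}$ and $\chi_j(v)=\chi(\langle v,\bar\Xi_j-E\Xi\rangle)$. Chebyshev's inequality gives $E\chi_j(v)\le1/32$. Symmetrization and contraction give

$$E\sup_vJ^{-1}\sum_j\{\chi_j(v)-E\chi_j(v)\}\le Ct^{-1}(\operatorname{tr}\Sigma/n)^{1/2}\le1/32.$$

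By the bounded differences inequality, the supremum exceeds its mean by more than $1/16$ with probability at most $e^{-J/128}$. □

Primes will refer to a second measure $Q\in\mathcal P_D$, with support $M'$, that also satisfies (6.3).

LEMMA 5. *Let $D_1=\dim V$ and $0<\eta\le1$, and suppose that*

$$n\ge\eta^{-2}\big\{K^dJ+\sigma^2K^{2\beta+d}\Lambda_1(K)^{C_0}(D_1+J)\big\}. \tag{6.10}$$

*With high probability under $P$, the following hold at all grid points $\xi$.*

(a) $K^d|\operatorname{med}(w_\xi)-Pw_\xi|\le C\eta$.

(b) *Let $Q$ be as above, and let $x\in M$ and $x'\in M'$ have projections within $C_1/K$ of $\xi$. Let $u\in V$ be a unit vector, and let $R(\zeta)$ have degree at most $q$ and $\|R\|\le1$. Then $f=\langle u,F'_{x'}\rangle$ and $\phi=w_\xi Rf$ satisfy*

$$K^d|\operatorname{med}(\phi)-P\phi|\le C\eta\big\{(K^dP\phi^2)^{1/2}+|f(x)|+K^{-\beta}\big\}.$$

PROOF. We apply Lemma 4 twice at each of the at most $(CK)^k$ grid points.

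First apply it to the extrapolations of $w\zeta^\alpha$, $|\alpha|\le2q$, linearly transformed to have identity covariance. This vector has bounded dimension. By (6.8) and (6.10), for every $G(\zeta)$ of degree at most $2q$, all but $J/8$ block averages estimate $P(wG)$ with error at most

$$C\eta K^{-d}\big\{(K^dP(wG)^2)^{1/2}+K^{1-\beta}\|G\|\big\}. \tag{6.11}$$

Taking $G=1$ proves (a).

If $\xi$ is within $C_1/K$ of $\Pi M$, fix $x_\xi\in M$ with $|\Pi x_\xi-\xi|\le C_1/K$. Let $\Xi$ collect the extrapolations of $w\zeta^\alpha\langle u,F_{x_\xi}\rangle$, for $|\alpha|\le q$ and $u$ in an orthonormal basis of $V$. For each unit $u$, the function $\langle u,F_{x_\xi}\rangle$ is a polynomial of norm at most $C/K$ in $\zeta$ and one further variable as in Lemma 3. By (6.6), (6.7) and (6.8), the covariance of $\Xi$ satisfies

$$\|\Sigma\|\le CK^{-d}\big(K^{-2\beta}+\sigma^2\Lambda_1^{C_0}\big),\qquad\operatorname{tr}\Sigma\le CK^{-d}\big(K^{-2\beta}+D_1\sigma^2\Lambda_1^{C_0}\big).$$

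The term $K^{-2\beta}$ in the trace is not multiplied by $D_1$, because (6.6) bounds the whole vector. So for every $R$ and $u$, all but $J/8$ block averages estimate $P(wR\langle u,F_{x_\xi}\rangle)$ within $C\eta K^{-d-\beta}$.

Now write $f=\langle u,F_{x_\xi}\rangle+G_0$. The terms $\langle u,z\rangle$ cancel, so $G_0$ is a polynomial in $\zeta$ alone. It has degree at most $\ell$, and its nonconstant coefficients are $O(1/K)$. Evaluating at $z=x$ gives $\|G_0\|\le C(|f(x)|+1/K)$. By (6.6),

$$(K^dP(wRG_0)^2)^{1/2}\le(K^dP\phi^2)^{1/2}+CK^{-\beta}.$$

Use (6.11) with $G=RG_0$ and add the two errors. At least three quarters of the blocks obey the resulting bound, and hence so does the median. □

6.5. *Accuracy of the fitted manifold.* Say that $Q\in\mathcal P_D$ *passes* if $k\le k_0$, its support satisfies (6.3) and (6.4), and the following two conditions hold.

(T1) $K^d|\operatorname{med}(w_\xi)-Qw_\xi|\le c_w$ for all $\xi$.

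(T2) $K^d|\operatorname{med}(w_\xi R\langle u,F'_{x'}\rangle)|\le C_2K^{-\beta}$ for all $\xi$, all $x'\in M'$ with $|\Pi x'-\xi|\le C_1/K$, and all $u,R$ as in Lemma 5.

Take $Q=P$ and $x'=x$ in Lemma 5, and use (6.6). This shows that the true $P$ passes on the events of Lemmas 2 and 5, provided that $C_2$ is a large constant and $\eta$ a small one. The choice of $C_2$ does not depend on $\eta$.

LEMMA 6. *If $\eta$ is a sufficiently small constant, then on these events every passing $Q$ has $d_H(M,M')\le CK^{-\beta}$.*

PROOF. Fix $x\in M$ and a grid point $\xi$ within $1/(8K)$ of $\Pi x$. Let $x'\in M'$ minimize $|\Pi(x-x')|$. Both $P$ and $Q$ satisfy (T1), so (6.9) gives $|\Pi x'-\xi|\le C_1/K$. Minimality implies $S'_{x'}(x-x')=0$, and therefore $F'_{x'}(x)=x-x'$.

For a unit vector $u\in V$, put

$$f=\langle u,F'_{x'}\rangle,\qquad U(s)=f(p_x(s/K)),\qquad\varepsilon=\|U\|.$$

The degree of $U$ is at most $q$, and $U(0)=f(x)=\langle u,x-x'\rangle$. Regard $U$ as a polynomial in $\zeta$ through $s=KS_x(z-x)$. Since $f$ is Lipschitz on bounded sets, (6.6) gives

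$$|f-U|\le CK^{-\beta}(1+|\zeta|)^\beta\qquad\text{on }M.$$

Suppose that $\varepsilon>0$. Take $R=cU/\varepsilon$, with $c$ so small that $\|R\|\le1$, and let $\phi=w_\xi Rf$. Consider the point of $M$ with coordinate $s_0$ from (6.2). On a ball of radius $c/K$ around it we have $|U|\ge c\varepsilon$ and $|\zeta|\le1$. By (A2) and (6.7),

$$K^dP\phi\ge c\varepsilon-CK^{-\beta},\qquad(K^dP\phi^2)^{1/2}\le C(\varepsilon+K^{-\beta}).$$

Lemma 5(b) and (T2) now yield $c\varepsilon\le CK^{-\beta}+C\eta\varepsilon$. Hence $|\langle u,x-x'\rangle|\le\varepsilon\le CK^{-\beta}$ for every unit $u\in V$. Both points are within $C_VK^{-\beta}$ of $V$, so

$$\varepsilon_1:=\sup_{x\in M}\operatorname{dist}(x,M')\le CK^{-\beta}.$$

Conversely, fix $x'\in M'$. By (T1) and (6.9), some point of $M$ has its projection within $C/K$ of $\Pi x'$. That point is within $\varepsilon_1$ of $M'$, so (6.3) for $M'$ gives $\rho:=\operatorname{dist}(x',M)\le C/K$.

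Let $x\in M$ attain this distance, and let $N'$ be the projection onto the normal space of $M'$ at $x'$. By (A1) for $M'$,

$$|N'(z-x')|\le\varepsilon_1+C(|z-x'|+\varepsilon_1)^2\qquad\text{for }z\in M. \tag{6.12}$$

Apply this to $z=x$ and to $z=\gamma(t)$ with $|t|=1/K$. Since $\varepsilon_1\le CK^{-2}$, we get $\|N'T\|\le C/K$. The two tangent spaces have the same dimension, so the largest angle between them is $O(1/K)$. The vector $x-x'$ is normal to $M$ at $x$, and thus $|N'(x-x')|\ge\rho/2$. Then (6.12) gives $\rho/2\le\varepsilon_1+C(\rho+\varepsilon_1)^2$, and so $\rho\le C\varepsilon_1$. □

To define the estimator, fix a countable subfamily of $\mathcal P_D$ that is dense for the total variation distance between the laws of the data. Such a subfamily exists because these laws have Lebesgue densities. Let $\hat M$ be the support of the first member that passes, or of the first member if none does.

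Under the sample size conditions of Lemmas 2 and 5, every $Q$ passes with high probability under its own law. By density, some member of the subfamily passes with high probability under $P$. The loss is at most 2, so Lemma 6 gives $E\,d_H(\hat M,M)\le CK^{-\beta}$.

It remains to check those conditions. Lemma 2(a) applies when $n\ge C\Gamma(K)$, because $\min(\Lambda_1,\Lambda_2)\ge\max(1,\sigma^2)$. Put $K'=C_0K$, so that $\Lambda_1(K)^{C_0}\le\Lambda_1(K')$. We perform Step 2 exactly when $\sigma K>1$ and $\Lambda_1(K')>\Lambda_2(K')$.

If Step 2 is skipped, then $D_1=D$. Either $\Lambda_1(K)\le e$, or the minimum in $\Gamma(K')$ equals $\Lambda_1(K')$. In both cases $n\ge C\Gamma(K')$ implies (6.10).

If Step 2 is performed, the minimum in $\Gamma(K')$ equals $\Lambda_2(K')$, so $n\ge C\Gamma(K')$ suffices for Lemma 2(b). Also $\sigma K>1$ gives $K^2\le\Lambda_2(K)\le\Lambda_1(K')$. Hence

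$$D_1\le CK^{2\beta+d}\le C\Lambda_1(K')^{\beta+d}.$$

By (6.1), condition (6.10) follows from $n\ge C\Gamma((1+\beta+d)K')$.

In all cases $n\ge\Gamma(CK)$ is enough. Taking $K=\lfloor K_n/C\rfloor$ proves the upper bound of Theorem 1. When this $K$ is not large, the bound is trivial.

6.6. *Least favorable manifolds.* Let $M_0\subset B(0,1/2)\subset\mathbb R^{d+1}$ be a smooth compact hypersurface containing the flat disc $\{t\in\mathbb R^d:|t|\le r_0\}$. Let $X_0$ have the uniform law $P_0$ on $M_0$. Fix a smooth function $b$ on $\mathbb R^d$ with $0\le b\le1=b(0)$ and support in $B(0,1/8)$. The *bump at $s$* is the function $t\mapsto K^{-\beta}b(Kt-s)$. A scalar $s$ stands for a point on the first axis.

Let $g$ be a combination of bumps with coefficients in $[-1,1]$ and $1/2$-separated centers, supported in $|t|\le r_0/2$. For a unit vector $e\perp\mathbb R^d$, let $P_{g,e}$ be the law of $X_0+g(X_0)e$. The function $g$ has bounded $C^\beta$ norm and slope $O(1/K)$, and the support of $P_{g,e}$ lies in a subspace of dimension at most $d+2$. Thus $P_{g,e}\in\mathcal P_D$ under the hypothesis of the lower bound. If $ge$ and $g'e'$ differ by $K^{-\beta}/2$ at some point, the two supports are at Hausdorff distance at least $K^{-\beta}/4$.

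LEMMA 7. *There is a constant $c_1\in(0,1)$ such that, for large $K$, each of the following implies $\mathcal R\ge cK^{-\beta}$:*

(a) $n\le cK^d\log K$;

(b) $n\le c\sigma^2K^{2\beta+d}\Lambda_1(K)^{c_1}\log K$;

(c) $n\le cD\sigma^2K^{2\beta+d}\min\{\Lambda_1(K)^{c_1},\Lambda_2(K)\}$.

PROOF. For (a), take $H\asymp K^d$ disjoint bumps, each present independently with probability $1/2$. The number of bumps whose supports contain none of the $n$ latent points has mean at least $\sqrt H$. Its variance is at most its mean, so it is positive with probability at least $1/2$. Given the latent points, the presence of the first such bump is independent of the data. This proves (a).

For (b) and (c) we use Fano's inequality in the form of Tsybakov (2009), Theorem 2.5. Suppose that $H+1\ge3$ supports are pairwise $cK^{-\beta}$-separated, and that the law of $Y$ under each has Kullback–Leibler divergence at most $(\log H)/(10n)$ from the law under the first. Then $\mathcal R\ge cK^{-\beta}$. Put

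$$m=\lfloor c_1\min(\sigma^2K^2,K)\rfloor.$$

If $m=0$, then $\Lambda_1(K)\le e^{1/c_1}$. By convexity, the divergence between $P_{g,e}$ and $P_0$ after adding noise is at most $Eg(X_0)^2/(2\sigma^2)$. For a single bump this is at most $C\sigma^{-2}K^{-2\beta-d}$. Varying its position over $cK$ sites proves (b). Varying $e$ over a $1/2$-separated set of at least $\max(2,e^{cD})$ unit vectors proves (c).

Assume from now on that $m\ge1$, so that $\sigma K\ge1$. We bound $\chi^2$ divergences by moment matching, as in Cai and Low (2011) and Wu and Yang (2020). Write $\varphi$ for the noise density. Suppose that a measure agrees with $P_0$ on a flat disc with center $t_*$ and radius $\rho\le\sigma$. By Jensen's inequality, its convolution with $\varphi$ is at least

$$c\rho^d\varphi(\cdot-t_*). \tag{6.13}$$

For a compactly supported signed measure $\lambda$, Gaussian integration gives

$$\int\frac{(\lambda*\varphi)^2}{\varphi(\cdot-t_*)}=\iint e^{\langle x-t_*,x'-t_*\rangle/\sigma^2}\,d\lambda(x)\,d\lambda(x'). \tag{6.14}$$

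Let $I(f)$ denote this quantity for $d\lambda=f(t)\,dt$ on the flat disc. Suppose that $f$ is supported within $6m/K$ of $t_*$ and that its moments of degree below $2m$ vanish. Expanding the exponential,

$$I(f)\le\|f\|_1^2\sum_{i\ge2m}\frac1{i!}\Big(\frac{6m}{\sigma K}\Big)^{2i}\le\|f\|_1^2\sum_{i\ge2m}\Big(\frac{18em}{\sigma^2K^2}\Big)^i.$$

For small $c_1$, the last ratio is at most $e^{-2}(1+\sigma^2K)^{-1}$. Also $2m\ge c_1\min(\sigma^2K^2,K)$. Considering $\sigma^2K\le1$ and $\sigma^2K>1$ separately, we obtain

$$I(f)\le C\,m^{-2}e^{-m}\Lambda_1(K)^{-c_1}\|f\|_1^2. \tag{6.15}$$

*Hiding a position.* Let $\pi(s)=\prod_{j=-m}^m(s-j)$. This polynomial is odd, and $|\pi(s+1)|\ge|\pi(s)|$ for $s\ge-1/2$. Hence $|\pi(j\pm1/4)|\ge|\pi(1/4)|$ for $|j|\le m$. Each of the equations $\pi(s)=\pm\pi(1/4)$ therefore has exactly one root in each interval $[j-1/4,j+1/4]$. Their central roots are $1/4$ and $-1/4$. The two equations differ only in the constant term, so their root sets have the same power sums up to degree $2m$.

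Let $g$ and $g'$ be the sums of the bumps at the two root sets. They differ by $K^{-\beta}$ at one point. For every $j\ge1$, the function $g'^j-g^j$ has vanishing moments up to degree $2m$, and its $L_1$ norm is at most $CmK^{-j\beta-d}$.

Place $H\ge\max(2,cK/m)$ translates of $g$ along the first axis, with a flat disc of radius $1/K$ beside each. This is the first hypothesis. Each of the other $H$ hypotheses replaces one translate by the corresponding translate of $g'$. Apply (6.13) on the adjacent disc, and expand (6.14) in the coordinate along $e$. Using (6.15) and $K^{-\beta}\le\sigma$,

$$\chi^2\le CK^d\sum_{j\ge1}\frac{I(g'^j-g^j)}{j!\,\sigma^{2j}}\le C\sigma^{-2}K^{-2\beta-d}e^{-m}\Lambda_1(K)^{-c_1}.$$

Since $e^m\log H\ge c\log K$, this proves (b).

*Hiding a direction.* When $D=d+1$, (c) follows from (b), so let $D\ge d+2$. Take the nodes $s_j=j-1/2$, $-m<j\le m$. Let $\theta_j$ be the Lagrange weights for which $\sum_j\theta_jU(s_j)=U(0)$ whenever $\deg U<2m$. Explicitly,

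$$|\theta_j|=\frac{\prod_{i=1}^m(i-1/2)^2}{|s_j|\,(m-j)!\,(m+j-1)!}\le\frac1{2|s_j|}.$$

Here we used $\prod_{i=1}^m(i-1/2)^2\le\frac12m!\,(m-1)!$ and $(m-j)!\,(m+j-1)!\ge m!\,(m-1)!$.

Let $g$ be the bump at $0$ minus the sum of $\theta_j$ times the bump at $s_j$. Its moments of degree below $2m$ vanish, and

$$g(0)=\|g\|_\infty=K^{-\beta},\qquad\|g\|_1\le CmK^{-\beta-d},\qquad\int g^2\le CK^{-2\beta-d}.$$

The last bound is free of $m$ because $\sum_j\theta_j^2\le C$.

Compare $P_0$ with the measures $P_{g,e}$, where $e$ runs over a $1/2$-separated set of at least $\max(2,e^{cD})$ unit vectors orthogonal to $\mathbb R^{d+1}$. Let $W$ consist of the first $d+1$ coordinates of $Y$. Its law is the same under all these hypotheses. Integrating out the coordinate along $e$ gives the exact formula

$$\chi^2=\sum_{j\ge1}\frac{E\big[E\{g(X_0)^j\mid W\}^2\big]}{j!\,\sigma^{2j}}.$$

By (6.13) with $\rho=1/K$ and by (6.15), the term $j=1$ is at most $C\sigma^{-2}K^{-2\beta-d}\Lambda_1(K)^{-c_1}$.

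For the other terms, use (6.13) with $\rho=c(\sigma\wedge1)$ at each point of the support of $g$. It shows that the conditional density of $X_0$ given $W$ is at most $C(\sigma\wedge1)^{-d}$ there. For $j\ge2$ the numerator is therefore at most

$$C(\sigma\wedge1)^{-d}\Big(\int|g|^j\Big)^2\le C(\sigma\wedge1)^{-d}K^{-2j\beta-2d}.$$

Summing over $j$, with $K^{-\beta}\le\sigma$ and $\Lambda_2(K)\ge2$, we obtain

$$\chi^2\le C\sigma^{-2}K^{-2\beta-d}\big\{\Lambda_1(K)^{-c_1}+\Lambda_2(K)^{-1}\big\}.$$

Fano's inequality proves (c). □

Since $\Lambda_1(K)^{c_1}\ge\Lambda_1(c_1K)$, one of the three conditions of Lemma 7 holds whenever $n\le c\,\Gamma(c_1K)$. By (6.1), this is the case for $K=\lceil C\max(1,K_n)\rceil$ with $C$ large. The lower bound follows, and Theorem 1 is proved.
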